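\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{claim}[thm]{Claim}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{define}[thm]{Definition}
\newcommand{\F}{\mathbb{F}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Enc}{\mathrm{Enc}}
\newcommand{\Dec}{\mathrm{Dec}}
\newcommand{\enc}{\mathrm{enc}}
\newcommand{\dec}{\mathrm{dec}}
\newcommand{\law}{\mathrm{law}}
\newcommand{\same}{\mathsf{same}}

\begin{document}
\title{Low degree vs split-state tampering in small fields,\\ and applications to non-malleable codes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Suppose that a codeword in $\F^n$ is replaced by its image under a polynomial map of degree $d$. A code is non-malleable for such maps if the result always decodes either to the original message or to an unrelated one. Explicit codes were given for $d=1$ over $\F_2$ by Chattopadhyay and Li [STOC 2017], and for higher degrees by Ball, Chattopadhyay, Liao, Malkin and Tan [CRYPTO 2020], who need a field whose size grows with the block length and with the inverse of the error. The case of small fields was left open, even for quadratic maps over $\F_2$.

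We resolve this problem for every constant degree and every finite field. Over $\F_2$, our code encodes $k$ bits with error $2^{-\lambda}$ in length $(k+\lambda+d)^{O(d^2)}$. It therefore still has negligible error when the degree is of order $\sqrt{\log n/\log\log n}$. The proof reduces low degree tampering to split-state tampering. It uses a fact that also appears in the work of Bhowmick and Lovett on bias and rank: a low degree polynomial on an exponentially large cube is controlled by a short list of its derivatives.

As an application, we obtain explicit non-malleable codes for sparse polynomials of unrestricted degree, that is, for circuits made of a layer of AND gates followed by a layer of parity gates.
\end{abstract}

\section{Introduction}

Let $g:\F^n \to \F^n$ be a map over a finite field $\F$ whose coordinates are polynomials of degree at most $d$. An adversary who applies $g$ to a codeword can overwrite it with any other codeword, so errors can be neither corrected nor detected. Dziembowski, Pietrzak and Wichs~\cite{DPW10} introduced \emph{non-malleable codes} for this situation. Such a code guarantees that the adversary either preserves the message or replaces it with one that does not depend on it. The goal is to construct such codes explicitly.

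For $d=1$ and $\F=\F_2$ this was done by Chattopadhyay and Li~\cite{CL17}. Ball, Chattopadhyay, Liao, Malkin and Tan~\cite{BCLMT20} handled higher degrees over large prime fields. Their proof uses the Weil bound, and for $k$-bit messages and error $\eps$ it needs a field of size polynomial in $n$, $d$, $2^k$ and $1/\eps$. They left small fields open. To our knowledge, no explicit unconditional construction over $\F_2$ was known for any $d \ge 2$, even with one-bit messages and a small constant error. Here we give one for all finite fields.

We first recall the definition. A \emph{code} consists of a randomized map $\Enc:\{0,1\}^k \to \F^n$ and a deterministic map $\Dec:\F^n \to \{0,1\}^k \cup \{\bot\}$, such that $\Dec(\Enc(M))=M$ always. It is \emph{explicit} if both maps run in time polynomial in $n$ and $\log|\F|$, where the encoder may draw uniform field elements. It is \emph{non-malleable} with error $\eps$ for a family of maps if the following holds. For each $g$ in the family there is a random variable $D_g \in \{0,1\}^k \cup \{\bot,\same\}$ such that, for every message $M$, the distribution of $\Dec(g(\Enc(M)))$ is within statistical distance $\eps$ of that of $D_g$ with $\same$ replaced by $M$.

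\begin{thm}\label{thm:main}
There is an absolute constant $C$ such that the following holds. For every finite field $\F$ and all $d,k,\lambda \in \N$, there is an explicit code $\Enc:\{0,1\}^k \to \F^n$ with
$$
n \le (k+\lambda+d+\log|\F|)^{Cd^2}
$$
which is non-malleable with error $2^{-\lambda}$ for all maps $\F^n \to \F^n$ of degree at most $d$.
\end{thm}

Thus for fixed $d$ and $\F$, the code encodes $n^{\Omega(1)}$ bits with error $2^{-n^{\Omega(1)}}$. Taking $k=\lambda=\log^2 n$ and padding the codeword, we get error $n^{-\log n}$ for all degrees up to $c\sqrt{\log n/\log\log n}$, where $c>0$ is a constant.

\subsection{Sparse polynomials}

The degree of a polynomial is one measure of its complexity, and the number of its monomials is another. An \emph{XOR-AND circuit} has a layer of AND gates over input literals, followed by a layer of parity gates which compute the outputs. Its size is the number of AND gates, and fan-in is unrestricted. Explicit non-malleable codes are known for $\mathrm{AC}^0$ circuits~\cite{CL17,BDGMT18} and for a single layer of parity gates~\cite{CL17}. XOR-AND circuits belong to neither family, and we know of no earlier explicit unconditional code for them.

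\begin{thm}\label{thm:sparse}
For all $d,k \in \N$ there is an explicit code $\Enc:\{0,1\}^k \to \F_2^N$ with $N=(k+d)^{\Theta(d^2)}$ which is non-malleable with error $N^{-d}$ for all XOR-AND circuits of size at most $N^d$.
\end{thm}

A constant $d$ handles any prescribed polynomial size. Taking $k=d$ handles size $N^{\Omega(\sqrt{\log N/\log\log N})}$ with negligible error.

\subsection{Low rank tampering}

Both theorems follow from a result about a larger family. Say that $g:\F^n \to \F^n$ has \emph{$d$-rank at most $r$} if each of its coordinates can be written as $\Gamma(f_1,\ldots,f_r)$, where $f_1,\ldots,f_r$ are polynomials of degree at most $d$ and $\Gamma:\F^r \to \F$ is arbitrary. Each coordinate has its own $\Gamma$ and its own polynomials. We also let the adversary inspect the codeword before choosing the map.

\begin{define}\label{def:T}
The family $\T_{d,r}$ consists of the maps $v \mapsto g_{\phi(v)}(v)$, where $\phi:\F^n \to \F^r$ has degree at most $d$, and $g_z:\F^n \to \F^n$ has $d$-rank at most $r$ for each $z \in \F^r$.
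\end{define}

\begin{thm}\label{thm:rank}
There is an absolute constant $C$ such that the following holds. For every finite field $\F$ and all $d,r,k,\lambda \in \N$, there is an explicit code $\Enc:\{0,1\}^k \to \F^n$ with $n \le (k+\lambda+r+d+\log|\F|)^{Cd^2}$ which is non-malleable with error $2^{-\lambda}$ for $\T_{d,r}$.
\end{thm}

Theorem~\ref{thm:main} is the case $r=1$. Already $\T_{1,r}$ contains both the affine maps and the maps in which each output depends on $r$ inputs.

\subsection{Proof Overview}

In \emph{split-state} tampering, the codeword has two halves $L,R$, and the adversary applies an arbitrary function to each half separately. Explicit codes for this model are known. We encode $L$ and $R$ further, so that a degree $d$ attack on the result acts like a random split-state attack on $(L,R)$.

Part of our argument resembles a step in the proof by Bhowmick and Lovett~\cite[Section 3]{BL15} that bias implies low rank over large fields. They average over all derivatives of a polynomial along a small subspace, which makes the error exponentially small. They then note that these derivatives are determined by a short list of them, which keeps the rank small. We use a similar gap. A cube $\{x_0+\sum_i c_iw_i : c \in \{0,1\}^s\}$ has $2^s$ vertices, which is enough entropy to hide $L$. Yet a degree $d$ polynomial on the cube is determined by at most $(s+1)^d$ values. We do not use their theorem.

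Our codeword has a long part $x$, a much shorter part $y$, and a still shorter part $u$. Up to pads stored in $u$, the half $L$ is a hash of a few coordinates of $x$, with seed stored in $u$. The half $R$ is a polynomial of degree $d+1$ in $y$. Primes denote values after tampering.

We first remove the dependence of $R'$ on $L$. Expand $(y',u')$ as a polynomial in the short variables $(y,u)$. Its coefficients are degree $d$ polynomials in $x$, and there are few of them compared with the length of $x$. We show that a uniform $x$ can be generated by first drawing a cube on which all these coefficients are constant, and then drawing a uniform vertex $c$. Once the cube and $u$ are revealed, $R'$ depends on $y$ alone. The cube is independent of the seed, so $L$ stays nearly uniform.

We then remove the dependence of $L'$ on $R$. Reveal $u'$. The half $L'$ is now determined by a few degree $d$ polynomials in $(c,y)$. We reveal their restrictions to the cube, which amounts to revealing a short list of degree $d$ polynomials in $y$. After this, $L'$ depends on $c$ alone. The half $R$ stays nearly uniform, because it does not correlate with polynomials of degree $d$. Since $c$ and $y$ are independent given everything revealed, the attack is split-state.

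\subsection{Related work}

Explicit split-state codes for messages of any length were first given by Aggarwal, Dodis and Lovett~\cite{ADL14}. Reductions between tampering families were formalized in~\cite{ADKO15}. The plan of encoding the two halves at very different lengths, in order to reduce to the split-state model, is due to Ball, Dachman-Soled, Kulkarni and Malkin~\cite{BDKM16}, who treated local maps. It was extended to decision trees in~\cite{BGW19}. Those arguments use the fact that each output reads few inputs, which fails for polynomials. The pseudorandom restriction in Section~\ref{sec:sparse} follows the method of~\cite{BDGMT18}. For affine tampering, see also Li~\cite{Li23} and the recent work of Li and Zhong~\cite{LZ26}.

Randomized constructions handle any sufficiently small tampering family~\cite{CG14,FMVW14}, but give no way to certify the sampled code. Codes for general circuits of bounded size are known under hardness assumptions~\cite{BDL22}.

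Cohen and Tal~\cite{CT15} proved that $\F^m$ can be partitioned into affine subspaces of dimension $\Omega(m^{1/(d-1)!})$, on each of which a given degree $d$ polynomial is constant. Our Lemma~\ref{lem:cube} asks only for a distribution over cubes, and reaches dimension about $m^{1/d}$. Like their work, it relies on a theorem of Chevalley--Warning type.

Our codes have two limitations. Their rate is inverse polynomial, whereas constant rate is known for affine maps~\cite{Li23}. Also, over very large prime fields the codes of~\cite{BCLMT20} tolerate much higher degrees than ours.

\subsection{Organization}

Section~\ref{sec:prelim} collects notation and the known results that we use. Section~\ref{sec:cube} constructs the random cube. Section~\ref{sec:split} gives the reduction to split-state tampering and proves Theorem~\ref{thm:rank}. Section~\ref{sec:sparse} treats sparse polynomials.

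\section{Preliminaries}\label{sec:prelim}

Throughout, $\F$ is a field with $q$ elements, $\N=\{1,2,\ldots\}$, $[n]=\{1,\ldots,n\}$, and logarithms are to base $2$. The distribution of a random variable $X$ is $\law(X)$, and $U$ is the uniform distribution on the set at hand. We write $\|\mu-\mu'\|$ for the $\ell_1$ distance of two distributions, which is twice their statistical distance.

A \emph{cube} of dimension $s$ in $\F^m$ is a tuple $\CC=(x_0;w_1,\ldots,w_s)$ of vectors. Its \emph{vertices} are $x_c=x_0+\sum_i c_iw_i$ for $c \in \{0,1\}^s$. It is \emph{separated} if $x_c$ and $x_{c'}$ differ in more than $m/4$ coordinates whenever $c \ne c'$. We write $|c|$ for the Hamming weight of $c$. At most $(s+1)^d$ vectors $c \in \{0,1\}^s$ have $|c| \le d$. The next claim is the version for cubes of the observation from~\cite{BL15} described above.

\begin{claim}\label{claim:interp}
Let $f:\F^m \to \F$ have degree at most $d$. The values of $f$ at the vertices $x_c$ with $|c| \le d$ determine its values at all vertices, by a rule that depends neither on $f$ nor on the cube. If the former values all equal $\gamma$, then so do the latter.
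\end{claim}

\begin{proof}
If $|c|>d$, the iterated derivative of $f$ in the directions $\{w_i : c_i=1\}$ vanishes. That is, $\sum_{c' \le c}(-1)^{|c'|}f(x_{c'})=0$. Both statements follow by induction on $|c|$.
\end{proof}

We use two published theorems.

\begin{thm}[Warning; see {\cite[Theorem 6.11]{LN97}}]\label{thm:warning}
If $b$ polynomials of degree at most $d$ have a common zero in $\F^m$, then they have at least $q^{m-bd}$ common zeros.
\end{thm}

\begin{thm}[Split-state codes~\cite{ADL14,Li23}]\label{thm:ss}
For all $k,\lambda \in \N$ there is an explicit code $\{0,1\}^k \to \{0,1\}^a \times \{0,1\}^a$ with $a \le (k+\lambda)^{O(1)}$ which is non-malleable with error $2^{-\lambda}$ for all maps of the form $(L,R) \mapsto (f_1(L),f_2(R))$.
\end{thm}

\section{Low degree implies constant cubes}\label{sec:cube}

\begin{lemma}\label{lem:cube}
Let $d,s,b,m \in \N$, and let $Q:\F^m \to \F^b$ have degree at most $d$. There is a random cube $\CC$ of dimension $s$ in $\F^m$ such that:
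\begin{enumerate}
\item $Q$ takes the same value at all vertices of $\CC$.
\item For each fixed $c \in \{0,1\}^s$, the vertex $x_c$ is uniform in $\F^m$.
\item $\CC$ is separated, except with probability at most $3^s\, q^{db(s+1)^d}\, 2^{-m/8}$.
\end{enumerate}
\end{lemma}

The rest of this section proves the lemma. We build the cube by repeated doubling, as in the Cauchy--Schwarz arguments for Gowers norms. Let $\gamma$ be the value of $Q$ at a uniform point, and put $V_0=Q^{-1}(\gamma)$. For $j=1,\ldots,s$, draw $p_j,p_j'$ independently and uniformly from $V_{j-1}$, and set
$$
w_j=p_j'-p_j, \qquad V_j=\{x \in V_{j-1} : x+w_j \in V_{j-1}\}.
$$
The set $V_j$ is nonempty, as it contains $p_j$. Finally draw $x_0$ uniformly from $V_s$, and let $\CC=(x_0;w_1,\ldots,w_s)$. Unwinding the definition gives
\begin{equation}\label{eq:Vj}
V_j=\Big\{x \in \F^m : Q\Big(x+\sum_{i \le j}c_iw_i\Big)=\gamma \text{ for all } c \in \{0,1\}^j\Big\}.
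\end{equation}
The case $j=s$ is the first item of the lemma. The second item is the next claim.

\begin{claim}
For each fixed $c \in \{0,1\}^s$, the vertex $x_c$ is uniform in $\F^m$.
\end{claim}

\begin{proof}
Let $h_j=(\gamma,w_1,\ldots,w_j)$, which determines $V_j$, and let $a_j=x_0+\sum_{i>j}c_iw_i$. We show by downward induction on $j$ that, given $h_j$, the point $a_j$ is uniform in $V_j$. For $j=s$ this is the definition of $x_0$.

Suppose that it holds for some $j \ge 1$. Given $h_j$, the point $p_j$ is also uniform in $V_j$, since $V_j$ lists the first entries of the pairs in $V_{j-1}^2$ with difference $w_j$. So $(h_j,a_j)$ and $(h_j,p_j)$ have the same distribution. Hence $(h_{j-1},a_{j-1})=(h_{j-1},a_j+c_jw_j)$ is distributed as $(h_{j-1},p_j)$ if $c_j=0$, and as $(h_{j-1},p_j')$ if $c_j=1$. In both cases the second entry is uniform in $V_{j-1}$ given $h_{j-1}$. This completes the induction.

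For $j=0$ we get that $x_c$ is uniform in $Q^{-1}(\gamma)$ given $\gamma$. By the choice of $\gamma$, it is uniform in $\F^m$.
\end{proof}

For an arbitrary function $Q$, the sets $V_j$ could shrink very quickly, since \eqref{eq:Vj} imposes $b2^j$ conditions. Low degree prevents this.

\begin{claim}\label{claim:large}
For every $0 \le j \le s$ we always have $|V_j| \ge q^{m-db(s+1)^d}$.
\end{claim}

\begin{proof}
By Claim~\ref{claim:interp}, the conditions in \eqref{eq:Vj} with $|c| \le d$ imply the others. So $V_j$ is a nonempty set defined by at most $b(s+1)^d$ equations of degree at most $d$ in $x$. Apply Theorem~\ref{thm:warning}.
\end{proof}

We can now prove the third item. Suppose that $x_c$ and $x_{c'}$ differ in at most $m/4$ coordinates, and let $j$ be the last index where $c$ and $c'$ differ. Then $w_j+\sum_{i<j}\delta_iw_i$ has at most $m/4$ nonzero coordinates, for some $\delta \in \{-1,0,1\}^{j-1}$. There are fewer than $3^s$ choices of $(j,\delta)$.

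Fix one choice, and condition on $h_{j-1}$ and $p_j$. The event then requires $p_j'$ to lie in a fixed Hamming ball of radius $m/4$. A uniform point of $\F^m$ has expected distance at least $m/2$ from the center, so by Hoeffding's inequality the ball has at most $2^{-m/8}q^m$ points. As $p_j'$ is uniform in $V_{j-1}$, Claim~\ref{claim:large} bounds the probability of the event by $q^{db(s+1)^d}2^{-m/8}$. A union bound finishes the proof of Lemma~\ref{lem:cube}.

\section{Low degree tampering implies split-state tampering}\label{sec:split}

This section establishes the following reduction.

\begin{thm}\label{thm:red}
Let $d,\ell \in \N$ with $\ell \ge \max\{2,d,\log q\}$. There is an explicit randomized map $\enc:\F^\ell \times \F^\ell \to \F^n$ with $n \le \ell^{O(d^2)}$, and an explicit map $\dec:\F^n \to \F^\ell \times \F^\ell$ which inverts it, with the following property. For every $g \in \T_{d,\ell}$ there is a random pair $(f_1,f_2)$ of functions $\F^\ell \to \F^\ell$ such that, for all $L_0,R_0 \in \F^\ell$,
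$$
\Big\|\law\big(\dec(g(\enc(L_0,R_0)))\big)-\law\big(f_1(L_0),f_2(R_0)\big)\Big\| \le 2^{-\ell}.
$$
\end{thm}

The distribution of $(f_1,f_2)$ does not depend on $(L_0,R_0)$. We first check that this gives the codes we want.

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
Take the code of Theorem~\ref{thm:ss} with error $2^{-\lambda-1}$ and halves of length $a$. Let $\ell=\max\{a,r,d,\lambda+1,\lceil\log q\rceil\}$. View each half as an element of $\F^\ell$ by padding it with zeros, and apply $\enc$. To decode, apply $\dec$, keep the first $a$ symbols of each half, replace nonzero symbols by $1$, and run the split-state decoder. The length is $\ell^{O(d^2)}$, as required.

Let $g \in \T_{d,r} \subseteq \T_{d,\ell}$. Each pair $(f_1,f_2)$ induces a split-state attack on $\{0,1\}^a \times \{0,1\}^a$. Define $D_g$ by drawing $(f_1,f_2)$ as in Theorem~\ref{thm:red}, and then drawing the random variable that Theorem~\ref{thm:ss} provides for the induced attack. The total error is at most $2^{-\ell}+2^{-\lambda-1} \le 2^{-\lambda}$.
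\end{proof}

\subsection{Basic definitions}

\paragraph{Parameters.}
Let $C_1$ be a large absolute integer constant, and set
\begin{align*}
\eta&=2^{-6\ell^2}, & s&=14\ell^2, & t&=6s,\\
m&=\ell^{C_1d^2}, & \kappa&=\lceil\log m\rceil, & n_u&=\ell t+\kappa t+2\ell,\\
b_y&=\ell+\ell n_u+\ell t(s+1)^d, & T&=2^{2d+1}(\ell b_y+7\ell^2), & n_y&=\ell T(d+1),\\
b_x&=\ell(n_y+n_u+1)^{d+1}, & n&=m+n_y+n_u.
\end{align*}
The numbers $b_x$ and $b_y$ bound how many polynomials in $x$ and in $y$, respectively, the analysis will fix. We need
\begin{equation}\label{eq:m}
m \ge 8\big(\ell d\, b_x(s+1)^d+2s+6\ell^2\big).
\end{equation}
To see that this holds, note that $\kappa \le C_1\ell^3$. Hence $n_u,b_y,n_y \le C_1\ell^{O(d)}$, where the implied constant does not depend on $C_1$. The right side of \eqref{eq:m} is thus at most $C_1^{d+1}\ell^{O(d^2)} \le \ell^{O(d^2)+2d\log C_1}$, which is at most $m$ when $C_1$ is large. In particular $n \le \ell^{O(d^2)}$. We will often use that $q \le 2^\ell$.

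\paragraph{The left half.}
A \emph{seed} $\sigma \in \F^{\ell t+\kappa t}$ consists of a matrix $A \in \F^{\ell \times t}$ and $t$ strings in $\F^\kappa$. Read each string as an integer in base $q$ and reduce it modulo $m$. This gives indices $i_1,\ldots,i_t \in [m]$. For $x \in \F^m$ define
$$
H_\sigma(x)=A \cdot (x_{i_1},\ldots,x_{i_t})^{\top} \in \F^\ell.
$$
If $\sigma$ is uniform then the indices are independent. Since $q^\kappa \ge m$, each index takes each value with probability at least $1/(2m)$.

\paragraph{The right half.}
Index the coordinates of $y \in \F^{n_y}$ by $\nu \in [\ell]$, $j \in [T]$ and $0 \le i \le d$. Define $G:\F^{n_y} \to \F^\ell$ by
$$
G(y)_\nu=\sum_{j=1}^{T}\prod_{i=0}^{d}y_{\nu,j,i}.
$$

\paragraph{The encoding.}
Write a word $v \in \F^n$ as $v=(x,y,u)$, with $x \in \F^m$, $y \in \F^{n_y}$ and $u=(\sigma,\alpha,\beta) \in \F^{n_u}$. Here $\sigma$ is a seed and $\alpha,\beta \in \F^\ell$. Define
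$$
\dec(v)=\big(\alpha+H_\sigma(x),\ \beta+G(y)\big).
$$
The map $\enc(L_0,R_0)$ draws $x,y,\sigma$ uniformly, and sets $\alpha=L_0-H_\sigma(x)$ and $\beta=R_0-G(y)$. Thus, if $v$ is uniform, then $\dec(v)$ is exactly uniform, and conditioning $v$ on $\dec(v)=(L_0,R_0)$ gives exactly the distribution of $\enc(L_0,R_0)$.

\subsection{Proof of Theorem~\ref{thm:red}}

We state three lemmas, and prove them in the subsections below. The first two describe information that can be revealed without exposing the two halves.

\begin{lemma}\label{lem:left}
Fix a separated cube of dimension $s$ in $\F^m$, and let $c \in \{0,1\}^s$ be uniform. Then
$$
\E_\sigma\big\|\law(H_\sigma(x_c))-U\big\| \le \eta.
$$
\end{lemma}

\begin{lemma}\label{lem:right}
Let $\B$ be a partition of $\F^{n_y}$ into at most $q^{b_y}$ atoms, each defined by at most $b_y$ equations of degree at most $d$. Then, for uniform $y$,
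$$
\sum_{V \in \B}\Pr[y \in V] \cdot \big\|\law(G(y) \mid y \in V)-U\big\| \le \eta.
$$
\end{lemma}

The third lemma uses these to separate the two halves.

\begin{lemma}\label{lem:separate}
Let $\phi:\F^n \to \F^\ell$ have degree at most $d$, and let $g:\F^n \to \F^n$ have $d$-rank at most $\ell$. For uniform $v \in \F^n$, write $(L,R)=\dec(v)$ and $(L',R')=\dec(g(v))$. There is a finitely valued random variable $Z$, jointly distributed with $v$, such that:
\begin{enumerate}
\item $Z$ determines $\phi(v)$.
\item Given $Z$, the pair $(L,L')$ is independent of the pair $(R,R')$.
\item $\|\law(Z,L,R)-\law(Z) \times U\| \le 4\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:red}]
Write $g(v)=g_{\phi(v)}(v)$ as in Definition~\ref{def:T}. For each $z \in \F^\ell$, apply Lemma~\ref{lem:separate} to $\phi$ and $g_z$, and call the resulting random variable $Z_z$. Let $\Omega_z$ be the set of values of $Z_z$ which imply that $\phi(v)=z$.

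For $\omega \in \Omega_z$, define a distribution $\pi_{z,\omega}$ on pairs $(f_1,f_2)$ as follows. Draw each value $f_1(L_0)$ from $\law(L' \mid Z_z=\omega, L=L_0)$ and each value $f_2(R_0)$ from $\law(R' \mid Z_z=\omega, R=R_0)$, all independently. Where a conditioning event has probability zero, use the value $0$. Put
$$
\pi=\sum_{z}\sum_{\omega \in \Omega_z}\Pr[Z_z=\omega]\,\pi_{z,\omega}.
$$
The weights add up to $\sum_z\Pr[\phi(v)=z]=1$, so $\pi$ is a distribution.

Fix $L_0,R_0$. Let $E$ be the event $\dec(v)=(L_0,R_0)$, which has probability $q^{-2\ell}$. By the second item of Lemma~\ref{lem:separate}, conditioned on $E$ and on $Z_z=\omega$, the pair $\dec(g_z(v))$ is distributed as $(f_1(L_0),f_2(R_0))$ with $(f_1,f_2) \sim \pi_{z,\omega}$. So $\dec(g(\enc(L_0,R_0)))$ is distributed as $(f_1(L_0),f_2(R_0))$ with $(f_1,f_2)$ drawn from
$$
\pi'=\sum_{z}\sum_{\omega \in \Omega_z}\Pr[Z_z=\omega \mid E]\,\pi_{z,\omega}.
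$$
By the third item, $\sum_\omega|\Pr[Z_z=\omega \mid E]-\Pr[Z_z=\omega]| \le 4\eta q^{2\ell}$ for each $z$. Therefore
$$
\|\pi-\pi'\| \le 4\eta q^{3\ell} \le 4 \cdot 2^{-3\ell^2} \le 2^{-\ell}. \qedhere
$$
\end{proof}

\subsection{Proof of Lemma~\ref{lem:left}}

This is the leftover hash lemma~\cite{ILL89}, applied after sampling coordinates. Let $c \ne c'$. The vector $x_c-x_{c'}$ has more than $m/4$ nonzero coordinates, so each index of $\sigma$ hits one of them with probability at least $1/8$. All $t$ indices miss with probability at most $(7/8)^{6s} \le 2^{-s}$. If some index hits, then $H_\sigma(x_c-x_{c'})$ is uniform over the choice of $A$.

For independent uniform $c,c'$ we thus have
$$
\Pr_{\sigma,c,c'}[H_\sigma(x_c)=H_\sigma(x_{c'})] \le q^{-\ell}+2 \cdot 2^{-s}.
$$
Any distribution $\mu$ on $\F^\ell$ satisfies $\|\mu-U\|^2 \le q^\ell\sum_a\mu(a)^2-1$, by Cauchy--Schwarz. Averaging over $\sigma$ gives
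$$
\E_\sigma\big\|\law(H_\sigma(x_c))-U\big\| \le \sqrt{2q^\ell 2^{-s}} \le \sqrt{2^{1-13\ell^2}} \le \eta. \qquad\qed
$$

\subsection{Proof of Lemma~\ref{lem:right}}

Fix a nontrivial additive character $\chi$ of $\F$. We use the correlation bound of Babai, Nisan and Szegedy~\cite{BNS92}, and include its proof.

\begin{claim}\label{claim:corr}
Let $0 \ne \xi \in \F^\ell$, and let $f:\F^{n_y} \to \F$ have degree at most $d$. Then
$$
\big|\E_y\,\chi(\xi \cdot G(y)+f(y))\big| \le 2^{-\ell b_y-7\ell^2}.
$$
\end{claim}

\begin{proof}
Choose $\nu$ with $\xi_\nu \ne 0$. It suffices to prove the bound for each fixing of the variables whose first index is not $\nu$. The remaining variables form $d+1$ blocks $(y_{\nu,j,i})_{j \in [T]}$, one for each $0 \le i \le d$. Each monomial of $f$ misses some block, so $\chi(f)$ is a product of $d+1$ functions of modulus one, each independent of one block. Applying Cauchy--Schwarz once per block removes these functions. It shows that the $2^{d+1}$-th power of the absolute value of the average is at most
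$$
\E_h\,\chi\Big(\xi_\nu\sum_{j=1}^T\prod_{i=0}^d h_{j,i}\Big)=\Pr[h_{1,1}\cdots h_{1,d}=0]^T \le (1-2^{-d})^T,
$$
where the $h_{j,i} \in \F$ are independent and uniform. So the absolute value is at most $\exp(-T/2^{2d+1})$, and the claim follows from the choice of $T$.
\end{proof}

Let $V=\{y : F(y)=0\}$ be an atom, where $F$ has degree at most $d$ and $b \le b_y$ coordinates. For $\rho \in \F^\ell$,
$$
\Pr[y \in V,\ G(y)=\rho]=q^{-b-\ell}\sum_{\theta \in \F^b}\sum_{\xi \in \F^\ell}\E_y\,\chi\big(\theta \cdot F(y)+\xi \cdot (G(y)-\rho)\big).
$$
The terms with $\xi=0$ contribute $q^{-\ell}\Pr[y \in V]$. By Claim~\ref{claim:corr}, the others contribute at most $2^{-\ell b_y-7\ell^2}$ in absolute value. There are at most $q^{b_y+\ell} \le 2^{\ell b_y+\ell^2}$ pairs $(V,\rho)$, and summing over them proves the lemma. \qed

\subsection{Proof of Lemma~\ref{lem:separate}}

Write $g(v)=(x',y',u')$ with $u'=(\sigma',\alpha',\beta')$. For each coordinate of $g$, fix $\ell$ polynomials of degree at most $d$ which determine it. We say that they \emph{underlie} that coordinate.

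\paragraph{Fixing a cube.}
Let $\mathcal{P}$ list the coordinates of $\phi$ and the polynomials underlying the coordinates of $y'$ and $u'$. It has $\ell(1+n_y+n_u)$ members. Expand each member as a polynomial in $(y,u)$. It has at most $(n_y+n_u+1)^d$ coefficients, each of them a polynomial of degree at most $d$ in $x$. Collect all these coefficients into a map $Q:\F^m \to \F^{b_x}$.

Draw a cube $\CC$ by applying Lemma~\ref{lem:cube} to $Q$. Independently draw uniform $c \in \{0,1\}^s$, $y \in \F^{n_y}$ and $u \in \F^{n_u}$, and put $v=(x_c,y,u)$. By the second item of Lemma~\ref{lem:cube}, $v$ is uniform. By the third item and \eqref{eq:m}, the cube is separated except with probability $\eta$. By the first item,
\begin{equation}\label{eq:const}
f(x_c,y,u)=f(x_0,y,u) \qquad \text{for all } f \in \mathcal{P} \text{ and all } c,y,u.
\end{equation}

\paragraph{Fixing a partition.}
Given $(\CC,u)$, we define two lists of field elements. Both are functions of $y$ alone.

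The list $Z_1$ holds the values $f(x_0,y,u)$, where $f$ is a coordinate of $\phi$ or underlies a coordinate of $u'$. It has length $\ell+\ell n_u$. By \eqref{eq:const}, it determines $\phi(v)$ and $u'$. In particular, it determines the indices $i'_1,\ldots,i'_t$ of the tampered seed $\sigma'$.

The list $Z_2$ holds the values $f(x_{c^*},y,u)$, where $f$ underlies one of the coordinates $i'_1,\ldots,i'_t$ of $x'$, and $c^*$ ranges over the vectors in $\{0,1\}^s$ with $|c^*| \le d$. It has length at most $\ell t(s+1)^d$.

For fixed $(\CC,u)$, the pair $(Z_1,Z_2)$ partitions $\F^{n_y}$ into at most $q^{b_y}$ atoms. The value of $Z_1$ decides which polynomials appear in $Z_2$, so each atom is defined by at most $b_y$ equations of degree at most $d$ in $y$. We take
$$
Z=(\CC,u,Z_1,Z_2).
$$
This determines $\phi(v)$, which is the first item of the lemma.

\paragraph{Independence.}
Given $Z$, the vector $c$ is uniform, $y$ is uniform in an atom, and the two are independent. The second item therefore follows from the next claim.

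\begin{claim}
Given $Z$, the pair $(L,L')$ is a function of $c$, and the pair $(R,R')$ is a function of $y$.
\end{claim}

\begin{proof}
The variable $Z$ determines both $u$ and $u'$. So $L=\alpha+H_\sigma(x_c)$ is a function of $c$, and $R=\beta+G(y)$ is a function of $y$. By \eqref{eq:const}, $y'$ is a function of $y$, and hence so is $R'=\beta'+G(y')$.

It remains to consider $L'=\alpha'+H_{\sigma'}(x')$. It is determined by $u'$ and by the values $f(x_c,y,u)$, for the polynomials $f$ that appear in $Z_2$. Apply Claim~\ref{claim:interp} to the polynomial $x \mapsto f(x,y,u)$. It computes $f(x_c,y,u)$ from $Z_2$ and $c$, by a rule that does not involve $y$.
\end{proof}

\paragraph{Uniformity.}
The distribution of $L$ given $Z$ is a shift of the distribution of $H_\sigma(x_c)$ for uniform $c$. The seed $\sigma$ is uniform and independent of $\CC$. Apply Lemma~\ref{lem:left} when $\CC$ is separated, and use the trivial bound $2$ otherwise. This gives
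$$
\E_Z\|\law(L \mid Z)-U\| \le 3\eta.
$$
Applying Lemma~\ref{lem:right} for each fixed $(\CC,u)$ gives
$$
\E_Z\|\law(R \mid Z)-U\| \le \eta.
$$
As $L$ and $R$ are independent given $Z$, adding the two bounds proves the third item. \qed

\section{Application: Non-malleable codes for sparse polynomials}\label{sec:sparse}

We now prove Theorem~\ref{thm:sparse}, so in this section $\F=\F_2$. We hide each bit of the previous code in a long random block. With high probability this turns a small XOR-AND circuit into a low degree map.

\subsection{The encoding}

Let $D=12d$ and $\ell=(k+d)^{C_2}$, for a large absolute integer constant $C_2$. Let $\Enc_0$ be the code of Theorem~\ref{thm:rank} for $\T_{D,\ell}$ with error $2^{-\ell}$. Its length satisfies $n \le \ell^{2CD^2}$. Let $B=2^\kappa$ be the least power of two which is at least $\ell^{2CD^2}$. If $C_2$ is large enough then
\begin{equation}\label{eq:sparse}
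(D+1)\kappa \le \ell \qquad \text{and} \qquad 2\ell \le \sqrt{B}.
\end{equation}

Identify $[B]$ with the field of $B$ elements. To encode $M$, draw $v=\Enc_0(M)$ and a uniform polynomial $\psi$ of degree at most $D$ over this field. The codeword consists of the $(D+1)\kappa$ bits describing $\psi$, followed by $n$ blocks of $B$ bits each. Block $i$ holds $v_i$ in position $\psi(i)$, which we call \emph{live}. The other positions of the blocks hold independent uniform \emph{filler} bits. The decoder reads the polynomial, collects the bits at the positions it specifies, and decodes them with the decoder of $\Enc_0$.

The length is $N=nB+(D+1)\kappa$. It satisfies $B \le N \le B^3$, so $N=(k+d)^{\Theta(d^2)}$. Once $\psi$ and the filler bits are fixed, every gate of a circuit acting on the codeword is a polynomial in $v$.

\begin{lemma}\label{lem:restrict}
Fix an AND of literals. Except with probability $2B^{-(D+1)/2}$ over $\psi$ and the filler bits, it has degree at most $D$ as a polynomial in $v$.
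\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:sparse}]
Fix an XOR-AND circuit of size at most $N^d$. Call a choice of $\psi$ and the filler bits \emph{good} if all its AND gates have degree at most $D$ in $v$. This choice is independent of $M$ and $v$. By Lemma~\ref{lem:restrict} and $N \le B^3$, it fails to be good with probability at most
$$
2N^dB^{-6d-1/2} \le 2B^{-1/2}N^{-d} \le N^{-d}/2.
$$

Fix a good choice. Every output of the circuit now has degree at most $D$ in $v$. Let $\phi(v)$ be the tampered description of the polynomial, which has at most $\ell$ bits by \eqref{eq:sparse}. For each description $z$, let $g_z(v)$ be the $n$ tampered bits in the positions that $z$ specifies. The word passed to the decoder of $\Enc_0$ is $g_{\phi(v)}(v)$, and this map belongs to $\T_{D,\ell}$.

So each good choice has a random variable as in the definition of non-malleability, with error $2^{-\ell}$. Take their mixture, using $\bot$ for the choices that are not good. By \eqref{eq:sparse} we have $2^{-\ell} \le B^{-(D+1)} \le N^{-d}/2$, so the total error is at most $N^{-d}$.
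\end{proof}

\subsection{Proof of Lemma~\ref{lem:restrict}}

Any $D+1$ block positions are all live with probability at most $B^{-(D+1)}$. Indeed, two positions in the same block are never both live, and the values of $\psi$ are $(D+1)$-wise independent. Hence a fixed set of at most $2\ell$ block positions contains more than $D$ live ones with probability at most $(2\ell/B)^{D+1}$. By \eqref{eq:sparse} this is at most $B^{-(D+1)/2}$.

If the gate reads at most $2\ell$ block positions, we are done. Otherwise, fix $2\ell$ of the block positions it reads, and condition on a choice of $\psi$ for which at most $D$ of them are live. At least $2\ell-D \ge \ell$ of them then hold filler bits. Except with probability $2^{-\ell} \le B^{-(D+1)}$, one of these bits falsifies its literal, and the gate is identically zero in $v$. \qed

\begin{thebibliography}{BCLMT20}

\bibitem[ADKO15]{ADKO15} D.~Aggarwal, Y.~Dodis, T.~Kazana and M.~Obremski. Non-malleable reductions and applications. In \emph{STOC}, 2015.

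\bibitem[ADL14]{ADL14} D.~Aggarwal, Y.~Dodis and S.~Lovett. Non-malleable codes from additive combinatorics. In \emph{STOC}, 2014.

\bibitem[BNS92]{BNS92} L.~Babai, N.~Nisan and M.~Szegedy. Multiparty protocols, pseudorandom generators for logspace, and time-space trade-offs. \emph{J. Comput. Syst. Sci.}, 45(2), 1992.

\bibitem[BCLMT20]{BCLMT20} M.~Ball, E.~Chattopadhyay, J.-J.~Liao, T.~Malkin and L.-Y.~Tan. Non-malleability against polynomial tampering. In \emph{CRYPTO}, 2020.

\bibitem[BDGMT18]{BDGMT18} M.~Ball, D.~Dachman-Soled, S.~Guo, T.~Malkin and L.-Y.~Tan. Non-malleable codes for small-depth circuits. In \emph{FOCS}, 2018.

\bibitem[BDKM16]{BDKM16} M.~Ball, D.~Dachman-Soled, M.~Kulkarni and T.~Malkin. Non-malleable codes for bounded depth, bounded fan-in circuits. In \emph{EUROCRYPT}, 2016.

\bibitem[BDL22]{BDL22} M.~Ball, D.~Dachman-Soled and J.~Loss. (Nondeterministic) hardness vs.\ non-malleability. In \emph{CRYPTO}, 2022.

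\bibitem[BGW19]{BGW19} M.~Ball, S.~Guo and D.~Wichs. Non-malleable codes for decision trees. In \emph{CRYPTO}, 2019.

\bibitem[BL15]{BL15} A.~Bhowmick and S.~Lovett. Bias vs structure of polynomials in large fields, and applications in information theory. arXiv preprint, 2015.

\bibitem[CL17]{CL17} E.~Chattopadhyay and X.~Li. Non-malleable codes and extractors for small-depth circuits, and affine functions. In \emph{STOC}, 2017.

\bibitem[CG14]{CG14} M.~Cheraghchi and V.~Guruswami. Capacity of non-malleable codes. In \emph{ITCS}, 2014.

\bibitem[CT15]{CT15} G.~Cohen and A.~Tal. Two structural results for low degree polynomials and applications. In \emph{RANDOM}, 2015.

\bibitem[DPW10]{DPW10} S.~Dziembowski, K.~Pietrzak and D.~Wichs. Non-malleable codes. In \emph{ICS}, 2010.

\bibitem[FMVW14]{FMVW14} S.~Faust, P.~Mukherjee, D.~Venturi and D.~Wichs. Efficient non-malleable codes and key-derivation for poly-size tampering circuits. In \emph{EUROCRYPT}, 2014.

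\bibitem[ILL89]{ILL89} R.~Impagliazzo, L.~Levin and M.~Luby. Pseudo-random generation from one-way functions. In \emph{STOC}, 1989.

\bibitem[Li23]{Li23} X.~Li. Two source extractors for asymptotically optimal entropy, and (many) more. In \emph{FOCS}, 2023. arXiv:2303.06802.

\bibitem[LZ26]{LZ26} X.~Li and Y.~Zhong. Non-malleable affine extractors with small error and complexity lower bounds. arXiv:2610.02407, 2026.

\bibitem[LN97]{LN97} R.~Lidl and H.~Niederreiter. \emph{Finite Fields}. Cambridge University Press, second edition, 1997.

\end{thebibliography}

\end{document}
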